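\documentclass[12pt]{article}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\hb}{\mathsf h}
\newcommand{\cb}{\mathsf c}
\newcommand{\ho}{\mathsf H}
\newcommand{\co}{\mathsf C}
\newcommand{\fo}{\mathsf F}
\newcommand{\so}{\mathsf S}
\newcommand{\mcl}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

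\title{Exact exponents for directed distances on Fortuin--Kasteleyn and active-tree-decorated planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the growth exponents of shortest and longest directed paths in a two-parameter family of decorated random planar maps, encoded by hamburger-cheeseburger words with flexible and stale orders. On the critical Fortuin--Kasteleyn (FK) map with $q\in(0,4)$, the shortest path which is hit in order by the FK exploration and spans $n$ steps of the Peano curve has length of order $n^{\kappa/(4\kappa-8)}$, where $\sqrt q=-2\cos(4\pi/\kappa)$. For active spanning trees with $\kappa\in(8,12)$, the corresponding exponent is $\kappa/24$. Earlier exact exponents for shortest directed paths concern Liouville quantum gravity parameters $\gamma\le\sqrt2$. Our results cover every $\gamma\in(\sqrt2,2)$, and give an interval of exponents for each $\gamma\in(\sqrt{4/3},2)$. All of the bounds are sharp up to constants.
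\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

We study directed paths on the random planar maps encoded by Sheffield's hamburger-cheeseburger model \cite{She} and by its extension due to Gwynne, Kassel, Miller, and Wilson \cite{GKMW}. These include critical Fortuin--Kasteleyn (FK) maps and maps decorated by an active spanning tree \cite{KW}. They converge in the peanosphere sense \cite{DMS} to $\gamma$-Liouville quantum gravity (LQG) decorated by $\mathrm{SLE}_\kappa$, with $\gamma=4/\sqrt\kappa$. LQG motivates the problem, but it plays no role in the proofs.

Undirected distances in such a map are governed by the dimension of the $\gamma$-LQG metric, for which we know of no formula unless $\gamma=\sqrt{8/3}$. Borga and Gwynne \cite{BG} discovered that \emph{directed} distances can be exactly solvable for other values of $\gamma$. They showed that longest and shortest directed paths in bipolar-oriented triangulations ($\gamma=\sqrt{4/3}$) have exponents $3/4$ and $3/8$, and conjectured the existence of directed LQG metrics. They also proposed studying shortest paths which are hit in order by a distinguished curve on the map, and announced work in progress in several such directions. Their examples were the contour of a uniform spanning tree and a percolation interface. These correspond to the values $q=0$ and $q=1$ of the FK parameter.

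For spanning trees ($\gamma=\sqrt2$), Borga, Gwynne, and Wang \cite{BGW} obtained the exponent $1/3$. Bipolar-oriented maps with general face weights were treated in \cite{Bus,Uni}, where the exponents are $2/(4\mp\gamma^2)$ for $\gamma\in(0,\sqrt2)$. Tightness of longest path distances in those maps was proven in \cite{BGS}. In each of these works $\gamma\leq\sqrt2$, and the map is encoded by a walk with independent increments. To our knowledge, the literature contains no exact exponent for shortest directed paths with $\gamma>\sqrt2$, which is the range of the FK model.

We solve this problem for all $q\in(0,4)$, as a special case of a formula with two parameters. The first parameter determines $\gamma\in(\sqrt{4/3},2)$. The second determines which paths are allowed, and the exponents vary continuously with it.

The walk which encodes our maps does not have independent increments, since its next step depends on the way two stacks are interleaved. We deal with this using ideas from \cite{GKMW}. That paper enlarges Sheffield's alphabet by a \emph{stale order}, and shows that the map depends only on the difference between the frequencies of flexible and stale orders. It then cuts the word into i.i.d.\ blocks by reading it backward, and obtains the limiting covariance from the fact that a block has mean net burger count zero. For us, the freedom in the alphabet supplies the second parameter. The blocks remove the dependence on the interleaving, and the mean zero identity determines an angle from which the exponents follow.

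From \cite{BG} we take the principle that the distance profile along the boundary of the explored region should have independent increments, whose law solves a recursive equation. We do not construct this profile as a limit. Instead we guess its law and check stationarity, as is commonly done in last passage percolation \cite{BCS}. The main new ingredient is a factorization identity (Lemma~\ref{lem-factor}) which makes this check possible without any knowledge of the interleaving.

\subsection{Basic notation}

We write $\N=\{1,2,\dots\}$, and intervals of indices are understood to be intervals of integers. The letters $c$ and $C$ denote positive constants which depend only on the parameters of the model and may change from line to line. For positive random variables $Y_n$ and numbers $a_n>0$, we write $Y_n\asymp a_n$ if both $Y_n/a_n$ and $a_n/Y_n$ are tight. Kernels act on measures from the right.

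\subsection{The burger model}\label{sec-model}

Throughout the paper we fix $p_\fo,p_\so\geq0$ with
\begin{equation}\label{eqn-range}
0<p_\fo+p_\so<1\qquad\text{and}\qquad p_\fo-p_\so<1/2 ,
\end{equation}
and we set $r:=1-p_\fo-p_\so$ and $\bar p:=p_\fo-p_\so$. Let $X=(X_i)_{i\in\Z}$ be i.i.d.\ symbols with
\[
\PP(\hb)=\PP(\cb)=\frac14,\qquad \PP(\ho)=\PP(\co)=\frac r4,\qquad \PP(\fo)=\frac{p_\fo}2,\qquad \PP(\so)=\frac{p_\so}2 .
\]
The symbols $\hb$ and $\cb$ produce a hamburger and a cheeseburger. Each of the other symbols is an order, which consumes one burger. The \emph{ordinary} orders $\ho$ and $\co$ consume the freshest hamburger and the freshest cheeseburger, respectively. The two \emph{special} orders look at the type of the freshest burger: $\fo$ consumes that burger, and $\so$ consumes the freshest burger of the other type. By \cite[Appendix~A]{GKMW}, a.s.\ each symbol $X_i$ has a match $X_{\phi(i)}$, and infinitely many burgers of each type are available at each time.

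The reduced word $X(a,b)$ consists of the symbols of $X_a\cdots X_b$ whose match is not in $[a,b]$. We denote its length by $|X(a,b)|$. We will often use the following \emph{locality} property: the matches inside $[a,b]$ are determined by $X_a\cdots X_b$. Indeed, if some burger produced since time $a$ is available, then the freshest burger is one of these. If none is available, the next order has no match in $[a,b]$.

Replace each special order by the ordinary order for the burger which it consumes. The resulting word $X'$ encodes an infinite planar map $M$ with a spanning tree $T$ \cite{She,Chen}. By \cite[Lem.~1.11 and Cor.~1.13]{GKMW}, the law of $X'$ depends only on $\bar p$, and $(M,T)$ is the local limit of tree-decorated maps weighted by $y^{\#\{\text{active edges}\}}$. An edge is active if its order consumes the freshest burger. The relevant parameters are
\begin{equation}\label{eqn-params}
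y:=\frac{1+\bar p}{1-\bar p}\in(0,3),\qquad \cos\theta:=\frac{1-y}{2}=-\frac{\bar p}{1-\bar p},\qquad \theta=\frac{4\pi}{\kappa}=\frac{\pi\gamma^2}4\in\Big(\frac\pi3,\pi\Big).
\end{equation}

Let $d(i)$ and $d^*(i)$ be the net changes in the numbers of available hamburgers and cheeseburgers between times $0$ and $i$. By \cite[Thm.~2.5]{She} and \cite[Cor.~1.16]{GKMW}, we have the following convergence in law, uniformly on compact sets:
\begin{equation}\label{eqn-bm}
n^{-1/2}\big(d(\lfloor nt\rfloor),d^*(\lfloor nt\rfloor)\big)_{t\ge0}\ \longrightarrow\ \text{a Brownian motion with correlation $-\cos\theta$.}
\end{equation}
The word $X(1,n)$ contains $-\min_{[0,n]}d-\min_{[0,n]}d^*$ orders, $d(n)-\min_{[0,n]}d$ hamburgers, and $d^*(n)-\min_{[0,n]}d^*$ cheeseburgers. In particular, $n^{-1/2}|X(1,n)|$ is tight.

Our second parameter is
\begin{equation}\label{eqn-tau}
\tau:=\frac{2p_\so}{1-\bar p}=\frac{2p_\so}{r+2p_\so}.
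\end{equation}
Given $X'$, the orders are special independently, with probability $\tau$ for an inactive edge and $1-(1-\tau)/y$ for an active edge. Condition~\eqref{eqn-range} allows every $y\in(0,3)$ and every $\tau\in[\max(1-y,0),1)$, apart from $(y,\tau)=(1,0)$.

\subsection{Directed paths}\label{sec-paths}

\begin{defn}\label{def-graph}
Let $\mcl G$ be the directed graph on $\Z$ with an edge $i-1\to i$ whenever $X_i$ is not a special order, and a \emph{shortcut} $\phi(i)-1\to i$ whenever $X_i$ is an order. For $a<v$, an \emph{$a$-path to $v$} is a directed path $v_0\to v_1\to\dots\to v_m=v$ with $v_0\le a<v_1$. We write $D_-(a,v)$ and $D_+(a,v)$ for the smallest and largest lengths $m$ of such a path.
\end{defn}

Every vertex has one or two incoming edges, so $a$-paths exist. Geometrically, the vertices of $\mcl G$ are the edges of the medial graph of $M$, listed in the order in which the Peano curve of $T$ traverses them. The curve passes twice by each edge $e$ of $M$, once from $j-1$ to $j$ and once from $i-1$ to $i$, where $j=\phi(i)<i$. The shortcut $j-1\to i$ is the turn which the curve would make if $e$ were exchanged with its dual edge. Thus a directed path is a path on the oriented medial graph which is hit in order by the Peano curve, and which does not use the second passage by an edge with a special order.

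\begin{remark}\label{rem-fk}
If $p_\so=0$, then $X$ encodes the critical FK map with $\sqrt q=y-1$. The FK exploration toward $n$ is the Peano curve with all of the intervals $[\phi(i),i-1]$ for which $X_i=\fo$ and $i\le n$ removed. No edge of $\mcl G$ leaves such an interval, because every burger produced in $(\phi(i),i)$ is consumed before time $i$. Hence the directed paths to $n$ are exactly the oriented medial paths to $n$ which are hit in order by the FK exploration. The longest one is the exploration itself.
\end{remark}

We will first study a version of these distances with random weights. Let $(\omega_i)_{i\in\Z}$ be i.i.d.\ exponential variables with mean $1/2$, independent of $X$. Fix a sign $\ep\in\{-,+\}$, which we identify with $\mp1$ in the obvious way ($\ep=-1$ for shortest paths and $\ep=+1$ for longest paths). Write $\opt=\min$ if $\ep=-$ and $\opt=\max$ if $\ep=+$.

A \emph{labeling} starting at time $a$ consists of a number $B(a)$ and a label $\ell(j)\in\R$ for each burger $X_j$ which is available at time $a$. It is extended to times $i>a$ by setting $\ell(i)=B(i-1)$ if $X_i$ is a burger, and
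\begin{equation}\label{eqn-bellman}
B(i)=\omega_i+\begin{cases} B(i-1)& \text{if $X_i$ is a burger,}\\ \opt\{B(i-1),\ell(\phi(i))\}&\text{if $X_i$ is an ordinary order,}\\ \ell(\phi(i))&\text{if $X_i$ is a special order.}\end{cases}
\end{equation}
The \emph{state} at time $i$ is the pair $\sigma_i=(x,x^*)\in\R^\N\times\R^\N$ such that the $k$th freshest hamburger has label $B(i)-x_1-\dots-x_k$, and the $k$th freshest cheeseburger has label $B(i)-x_1^*-\dots-x_k^*$. The state does not record how the two types of burgers are interleaved, so $(\sigma_i)$ is not a Markov chain.

\subsection{Statement of main results}

Define
\begin{equation}\label{eqn-alpha}
\alpha_+:=\frac2\pi\arctan\Big(\frac{1+\tau}{1-\tau}\,\tan\frac\theta2\Big)\in(0,1)\qquad\text{and}\qquad \alpha_-:=2-\alpha_+\in(1,2).
\end{equation}

\begin{thm}\label{thm-main}
For all $p_\fo$ and $p_\so$ satisfying~\eqref{eqn-range},
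\[
D_-(0,n)\asymp n^{1/(2\alpha_-)}\qquad\text{and}\qquad D_+(0,n)\asymp n^{1/(2\alpha_+)} .
\]
\end{thm}

When there is only one kind of special order, the exponents are rational functions of $\kappa$. If $p_\so=0$, then $\tau=0$ and $\alpha_+=\theta/\pi$. If $p_\fo=0$, then $\tau=2\cos\theta$, and the identity $\tan\frac{3\theta}2=\frac{2\cos\theta+1}{2\cos\theta-1}\tan\frac\theta2$ gives $\alpha_-=3\theta/\pi$.

\begin{cor}\label{cor-fk}
On the critical FK map with $q\in(0,4)$, so that $p_\so=0$ and $\kappa\in(4,8)$,
\[
D_-(0,n)\asymp n^{\kappa/(4\kappa-8)}\qquad\text{and}\qquad D_+(0,n)\asymp n^{\kappa/8}.
\]
On the active-tree-decorated map with $y\in(0,1)$ and $p_\fo=0$, so that $\kappa\in(8,12)$,
\[
D_-(0,n)\asymp n^{\kappa/24}\qquad\text{and}\qquad D_+(0,n)\asymp n^{\kappa/(4\kappa-24)}.
\]
\end{cor}

The shortest path exponents for $q=1,2,3$ are $3/8$, $2/5$, and $3/7$. Both formulas for $D_-$ tend to $1/3$ as $\kappa\to8$, which is the exponent of \cite{BGW}. The FK exponent $\kappa/8$ for $D_+$ is not new. By Remark~\ref{rem-fk} it describes the length of the exploration, and it agrees with the exponents in \cite{GMS,BLR}. For $\gamma<\sqrt2$, our graph allows a different class of paths than the bipolar orientations of \cite{Bus,Uni} do, and the exponents need not coincide.

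Theorem~\ref{thm-main} is deduced from the following description of the distance profile.

\begin{thm}\label{thm-stationary}
For each sign $\ep$ there is a probability measure $\mu$ on $\R$ with the following properties.
\begin{enumerate}
\item For each $n\in\N$ there is a random labeling starting at time $0$ such that, for every $i\in[0,n]$, the coordinates of $\sigma_i$ are i.i.d.\ with law $\mu$ and $\sigma_i$ is independent of $(X_j,\omega_j)_{i<j\le n}$.
\item Let $\xi$ have law $\mu$. There is a constant $c>0$ such that, as $u\to\infty$,
\[
\PP(\ep\xi>u)=(c+o(1))\,u^{-\alpha_\ep}\qquad\text{and}\qquad\PP(\ep\xi<-u)=(\tau c+o(1))\,u^{-\alpha_\ep}.
\]
If $\ep=-$, then also $\E\xi=0$.
\end{enumerate}
\end{thm}

In particular, the rescaled labels along the two stacks converge in law to two independent strictly $\alpha_\ep$-stable L\'evy processes.

\subsection{Outline}

In Section~\ref{sec-stationary} we prove the first part of Theorem~\ref{thm-stationary}. The state does evolve as a Markov chain when the word is read one block at a time, but the transition kernel is complicated. The key observation is that a block followed by a special order acts in a simple way, since the special order discards everything computed inside the block. A factorization identity shows that this is the only information about blocks which we need.

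In Section~\ref{sec-tail} we prove the second part. Stationarity gives two equations for the characteristic function of $\mu$. Together they determine its argument near the origin and the ratio of the two tails of $\mu$. A Mellin transform then yields $\alpha_\ep$.

In Section~\ref{sec-dist} we prove Theorem~\ref{thm-main}. The upper bound is immediate from stationarity. For the lower bound, we show that large fluctuations of the labels at time $n$ cannot all be inherited from time $0$. Section~\ref{sec-open} lists some open problems.

\section{A stationary law for the labels}\label{sec-stationary}

Throughout the rest of the paper the sign $\ep$ is fixed and $\alpha:=\alpha_\ep$.

\subsection{Blocks}\label{sec-blocks}

For a finite word $w$, let $\PP(w)$ be the product of the probabilities of its symbols. A \emph{block} is a word whose first symbol is a burger, and in which this is the only burger left unconsumed. An \emph{excursion} is a word which starts with a burger and leaves no burger unconsumed, but each of whose nonempty proper prefixes leaves some burger unconsumed.

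Fix a time $i$ and let $j_0:=i+1$. For $m\in\N$, let $j_m$ be the index of the freshest burger at time $j_{m-1}-1$. By locality, the word $W_m:=X_{j_m}\cdots X_{j_{m-1}-1}$ is the unique block which ends at time $j_{m-1}-1$. Hence the $W_m$ are i.i.d., and $\PP(W_m=w)=\PP(w)$ for each block $w$. This is the renewal decomposition of \cite[\S~3.3]{GKMW}. Every burger which is available at time $i$ has index $j_m$ for some $m$. Indeed, if its index is $t<j_m$, then it is available at time $j_m-1$, so $j_{m+1}\geq t$.

Let $K$ be the number of unmatched orders in $W_1$. They all consume burgers of the type opposite to the first symbol of $W_1$. By symmetry, this first symbol is uniform on $\{\hb,\cb\}$ and independent of $K$. We will use the identity
\begin{equation}\label{eqn-mean-one}
\E K=1 .
\end{equation}
This is the statement that the mean reduced length $\chi=1+\E K$ of a block equals $2$. It is proven in \cite[Cor.~3.15]{GKMW} for $p_\fo=0$, and in \cite[\S~3]{She} for $p_\so=0$ and $p_\fo<1/2$. The general case follows because $K$ is a function of $X'$, whose law depends only on $\bar p$.

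\subsection{A factorization identity}

Each symbol acts on the state in two stages. In the first stage, an $\hb$ replaces $x$ by $(0,x_1,x_2,\dots)$. An order which consumes a hamburger makes one of the two moves
\begin{equation}\label{eqn-moves}
\begin{aligned}
(x,x^*)&\mapsto\big((x_1+x_2,x_3,\dots),\,x^*\big)&&\text{if it is ordinary and $\ep x_1\geq0$,}\\
(x,x^*)&\mapsto\big((x_2,x_3,\dots),\,(x_1^*-x_1,x_2^*,\dots)\big)&&\text{otherwise.}
\end{aligned}
\end{equation}
The rules for cheeseburgers are symmetric. In the second stage, the weight $\omega_i$ is added to both $x_1$ and $x_1^*$.

Suppose that each special order in a word $w$ arrives while some burger of $w$ is available. Then $w$ determines the types of its orders, so it defines a Markov kernel $T_w$ on states, whose randomness comes from the weights. We set
\begin{gather*}
\mcl P:=\sum_{\text{blocks }w}\PP(w)T_w,\qquad \mcl E:=\sum_{\text{excursions }w}\PP(w)T_w,\qquad \mcl M:=\sum_{\text{blocks }w}\big(\PP(w\fo)T_{w\fo}+\PP(w\so)T_{w\so}\big),\\
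\mcl B:=\tfrac14(T_\hb+T_\cb),\qquad \mcl O:=\tfrac r4(T_\ho+T_\co).
\end{gather*}
The kernel $\mcl P$ has mass $1$ and $\mcl O$ has mass $r/2$. No excursion is a proper prefix of another, and each starts with a burger, so $\mcl E$ has mass at most $1/2$.

The next lemma is a Wiener--Hopf type identity. Its point is that the right side involves blocks only through $\mcl M$.

\begin{lem}\label{lem-factor}
We have
\begin{equation}\label{eqn-factor}
(I-\mcl P)(I-\mcl O-\mcl E)=I-\mcl B-\mcl O-\mcl M .
\end{equation}
Consequently, a probability measure which is invariant under $\mcl B+\mcl O+\mcl M$ is invariant under $\mcl P$.
\end{lem}

\begin{proof}
Let $\mcl W$ be the set of words which are either blocks or excursions. Let $w$ be a block, and let $v$ be either a single order or an excursion. Then $wv\in\mcl W$: it is a block if the first burger of $w$ survives, and an excursion otherwise. Moreover, $w$ is the longest proper prefix of $wv$ which is a block, since a burger of $v$ is available strictly inside $v$.

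Conversely, let $u\in\mcl W$ have length at least $2$, and let $w$ be its longest proper prefix which is a block. If the next symbol is an order, call it $v$. If it is a burger, let $v$ be the excursion which starts there. This excursion ends within $u$, because $u$ leaves no burger other than its first unconsumed. Then $wv\in\mcl W$ is a prefix of $u$. It cannot be a proper prefix which is a block, by maximality of $w$. It cannot be a proper prefix which is an excursion, since each nonempty proper prefix of $u$ leaves a burger unconsumed. So $u=wv$.

The words of length one in $\mcl W$ are $\hb$ and $\cb$. Also $T_{wv}=T_wT_v$ if $v$ is an ordinary order or an excursion. Summing over $\mcl W$ gives
\[
\mcl P+\mcl E=\mcl B+\mcl P\mcl O+\mcl M+\mcl P\mcl E,
\]
which is~\eqref{eqn-factor}.

If $\Pi$ is invariant under $\mcl B+\mcl O+\mcl M$, then the finite signed measure $\nu:=\Pi-\Pi\mcl P$ satisfies $\nu=\nu(\mcl O+\mcl E)$. The kernel $\mcl O+\mcl E$ has mass at most $(1+r)/2<1$, so $\nu=0$.
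\end{proof}

\subsection{A distributional equation}

Given a law $\mu$ on $\R$, let $\xi,\xi_0,\xi_1,\dots$ be samples from $\mu$ and let $\omega$ be exponential with mean $1$. We take these variables and $K$ to be independent. Using an independent choice among four cases, set
\begin{equation}\label{eqn-Y}
Y:=\begin{cases}0&\text{with probability }1/2,\\ \xi_0+\ep|\xi_1|&\text{with probability }r/2,\\ \xi_0+\dots+\xi_K&\text{with probability }p_\fo/2,\\ -(\xi_0+\dots+\xi_K)&\text{with probability }p_\so/2.\end{cases}
\end{equation}
We will consider the equation
\begin{equation}\label{eqn-rde}
\xi\overset{d}{=}\omega+Y .
\end{equation}

\begin{prop}\label{prop-invariant}
Suppose $\mu$ solves~\eqref{eqn-rde}, and let $\Pi$ be the law of a state whose coordinates are i.i.d.\ samples from $\mu$. Then $\Pi\mcl P=\Pi$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-factor}, it is enough to check invariance under $\mcl B+\mcl O+\mcl M$. For a finite measure $\nu$ on $\R$, let $\Pi[\nu]$ be the product measure obtained from $\Pi$ by replacing the factor for $x_1$ with $\nu$. Define $\Pi^*[\nu]$ in the same way using $x_1^*$. We compute the image of $\Pi$ just before the last weight is added.

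The symbol $\hb$ gives $\Pi[\delta_0]$, and $\cb$ gives $\Pi^*[\delta_0]$.

Next consider $\ho$. In the first case of~\eqref{eqn-moves}, the new value of $x_1$ is $x_2+\ep|x_1|$. In the second case, the new value of $x_1^*$ is $x_1^*+\ep|x_1|$. So we get $\Pi[\nu_1]+\Pi^*[\nu_2]$, where $\nu_1$ and $\nu_2$ are the laws of $\xi_0+\ep|\xi_1|$ restricted to $\{\ep\xi_1\ge0\}$ and $\{\ep\xi_1<0\}$. Adding the contribution of $\co$ gives $\Pi[\nu]+\Pi^*[\nu]$, where $\nu=\nu_1+\nu_2$ is the law of $\xi_0+\ep|\xi_1|$.

Finally, consider a block which starts with $\cb$ and has $k$ unmatched orders. It consumes the $k$ freshest hamburgers and no earlier cheeseburger. It leaves one new cheeseburger, whose label is the initial value of $B$. If the next symbol is $\fo$, then $B$ returns to its initial value, and the state becomes
\[
\big((x_1+\dots+x_{k+1},\,x_{k+2},\dots),\ x^*\big).
\]
If the next symbol is $\so$, then $B$ becomes the label of the $(k+1)$th hamburger, and the state becomes
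\[
\big((x_{k+2},x_{k+3},\dots),\ (-x_1-\dots-x_{k+1},\,x_1^*,x_2^*,\dots)\big).
\]
Blocks which start with $\hb$ are symmetric.

Summing these contributions with their probabilities gives $\frac12(\Pi[\nu_Y]+\Pi^*[\nu_Y])$, where $\nu_Y$ is the law of $Y$. Let $f$ be the characteristic function of $\mu$. By~\eqref{eqn-rde}, that of $Y$ is $(1-is)f(s)$. After we add the last weight, which has mean $1/2$, the pair $(x_1,x_1^*)$ therefore has characteristic function
\[
\frac{\frac12(1-is)+\frac12(1-is^*)}{1-i(s+s^*)/2}\,f(s)f(s^*)=f(s)f(s^*).
\]
The other coordinates are i.i.d.\ samples from $\mu$, independent of this pair.
\end{proof}

We now solve~\eqref{eqn-rde}. For shortest paths we need an integrable solution, which we obtain as a limit of solutions of subcritical equations.

\begin{lem}\label{lem-exist}
Equation~\eqref{eqn-rde} has a solution with $\E|\xi|^a<\infty$ for all $a\in(0,1/2)$. If $\ep=-$, it has a solution with $\E|\xi|<\infty$.
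\end{lem}

\begin{proof}
Consider a Galton--Watson tree whose offspring number $N$ equals $0$, $2$, or $K+1$ with probabilities $1/2$, $r/2$, and $(1-r)/2$. It is critical by~\eqref{eqn-mean-one}, hence finite. Let $\zeta$ be the sum of independent copies of $\omega$ over its vertices. The function $L(\lambda):=\E e^{-\lambda\zeta}$ satisfies $(1+\lambda)L=\E L^N$, so
\[
\lambda\geq\lambda L=\E\big[L^N-1+N(1-L)\big]\geq\tfrac r2(1-L)^2 .
\]
Thus $\zeta$ has moments of all orders less than $1/2$. The laws for which $|\xi|$ is stochastically dominated by $\zeta$ form a convex, weakly compact set. The map sending $\mu$ to the law of $\omega+Y$ is continuous, and it preserves this set by the triangle inequality. The Schauder--Tychonoff theorem gives the first assertion.

Now let $\ep=-$ and $m\in\N$. Define $Y_m$ by~\eqref{eqn-Y} with $K_m:=\min(K,m)$ in place of $K$. Since $K$ is unbounded, $\E K_m<1$. Consider the convex, weakly compact set of laws with $\E\xi=1$ and $\E\xi^2\le A$, where $A$ is to be chosen. On this set, the quantity
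\begin{equation}\label{eqn-b}
b:=1-\E Y_m=1-\frac r2-\frac{\bar p}2(1+\E K_m)+\frac r2\,\E|\xi|\ \geq\ \frac r2\,\E|\xi|
\end{equation}
depends continuously on $\mu$. The variable $b\omega+Y_m$ has mean $1$, and its second moment is
\[
2b+\E Y_m^2\leq\Big(r+\frac{1-r}2(1+\E K_m)\Big)A+\sqrt A+C_m .
\]
The coefficient of $A$ is less than $1$, so this is at most $A$ if $A$ is large. Hence the map sending $\mu$ to the law of $b\omega+Y_m$ has a fixed point.

Dividing this fixed point by $b$ gives a solution of $\xi\overset d=\omega+Y_m$, and~\eqref{eqn-b} shows that it satisfies $\E|\xi|\le2/r$. These solutions are tight as $m\to\infty$. Any subsequential limit solves~\eqref{eqn-rde} and is integrable by Fatou's lemma.
\end{proof}

From now on $\mu$ is a solution from Lemma~\ref{lem-exist}, chosen to be integrable if $\ep=-$.

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm-stationary}]
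Let $t\le0$ be the largest index of a burger which is produced by time $0$ and is still available at time $n$. Start a labeling at time $t-1$ from a state with law $\Pi$, independent of $X$ and the weights. We restrict it to times $i\ge0$.

Fix $i\in[0,n]$. Let $W_1,W_2,\dots$ be the blocks read backward from $i$, together with their weights, and let $F:=(X_j,\omega_j)_{i<j\le n}$. By Proposition~\ref{prop-invariant} and Kolmogorov's extension theorem, there are states $\sigma^0,\sigma^1,\dots$ with two properties. First, $\sigma^{m-1}$ is obtained by applying $W_m$ to $\sigma^m$. Second, $\sigma^m$ has law $\Pi$ and is independent of $(F,W_1,\dots,W_m)$.

We have $t=j_J$, where $J$ is the first $m$ such that $j_m\leq0$ and $X_{j_m}$ is available at time $n$. By locality, the event $\{J=m\}$ is determined by $(F,W_1,\dots,W_m)$. So $\sigma^J$ has law $\Pi$ and is independent of $(J,F,W_1,\dots,W_J)$. The same is true of our state at time $t-1$. Applying $W_J,\dots,W_1$ to both, we see that $(\sigma_i,F)$ and $(\sigma^0,F)$ have the same law.
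\end{proof}

\section{The tail exponent}\label{sec-tail}

In this section we prove the second assertion of Theorem~\ref{thm-stationary}. We write
\[
f(s):=\E e^{is\xi},\qquad \psi(s):=1-f(s),\qquad g(z):=\E z^K,\qquad I_\pm(s):=\E\big[\sin(s|\xi|);\ \pm\ep\xi>0\big].
\]
By~\eqref{eqn-rde}, $\mu$ has a density, so $\re\psi(s)>0$ for $s\neq0$.

\subsection{Two relations for the characteristic function}

For $0<|z|\le1$, define
\begin{equation}\label{eqn-U}
U(z):=\frac1z+(1-\bar p)z+\bar p\,g(z)-2=\frac{(1-z)^2}{z}+\bar p\,\E\big[z^K-1+K(1-z)\big].
\end{equation}
The second equality uses~\eqref{eqn-mean-one}.

\begin{lem}\label{lem-relations}
If $s\ne0$ and $f(s)\neq0$, then
\begin{gather}
U(f)=-2i\big(s+\ep(1-\bar p)(I_--\tau I_+)\big),\label{eqn-imag}\\
\big|\cos(2\arg\psi)-\cos\theta\big|\leq\frac{|U(f)|}{(1-\bar p)|\psi|}.\label{eqn-angle}
\end{gather}
\end{lem}

\begin{proof}
Consider $x_1-x_1^*$, which is the label of the freshest cheeseburger minus that of the freshest hamburger. Under $\Pi$, its characteristic function is $|f|^2$. After a block which starts with $\cb$, it equals the sum of the first $K+1$ coordinates of the initial $x$. After a block which starts with $\hb$, it equals minus the corresponding sum for $x^*$. Since $\Pi\mcl P=\Pi$,
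\begin{equation}\label{eqn-layer}
2|f|^2=f\,g(f)+\bar f\,g(\bar f).
\end{equation}

With $\tilde f(s):=\E e^{i\ep s|\xi|}$, equation~\eqref{eqn-rde} reads
\[
2(1-is)f=1+rf\tilde f+p_\fo\,f\,g(f)+p_\so\,\bar f\,g(\bar f).
\]
We eliminate the last term using~\eqref{eqn-layer} and divide by $f$. Since $1-\bar p=r+2p_\so$, the result is
\[
U(f)=-2is+r(f-\tilde f)+2p_\so(f-\bar f).
\]
Now $\re\tilde f=\re f$, while $\im f=\ep(I_+-I_-)$ and $\im\tilde f=\ep(I_++I_-)$. This gives~\eqref{eqn-imag}. In particular, $\re U(f)=0$.

Using~\eqref{eqn-layer} once more, together with~\eqref{eqn-params},
\begin{align*}
\re\big(fU(f)\big)&=1+(1-\bar p)\re f^2+\bar p|f|^2-2\re f\\
&=(1-\bar p)\re\psi^2+\bar p|\psi|^2=(1-\bar p)|\psi|^2\big(\cos(2\arg\psi)-\cos\theta\big).
\end{align*}
The left side equals $-\re(\psi U(f))$, because $\re U(f)=0$. This gives~\eqref{eqn-angle}.
\end{proof}

The identity $\E K=1$ makes the right side of~\eqref{eqn-angle} tend to zero as $s\to0$. The next lemma improves this to a power bound.

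\begin{lem}\label{lem-holder}
There are $\beta>1$, $\iota\in\{-1,1\}$, and $c_0\in\R$ such that, as $s\downarrow0$,
\begin{align}
I_+-I_-&=\iota\tan(\theta/2)\,\E[1-\cos s\xi]+O(|\psi|^\beta),\label{eqn-rel1}\\
I_--\tau I_+&=c_0s+O(|\psi|^\beta).\label{eqn-rel2}
\end{align}
Furthermore, $\E\xi^2=\infty$, and if $\xi$ is integrable then $\E\xi=0$.
\end{lem}

\begin{proof}
For $|z|\le1$ we have
\begin{equation}\label{eqn-taylor}
|z^K-1+K(1-z)|\le\min\big(2K|1-z|,\ K^2|1-z|^2\big).
\end{equation}
By dominated convergence, $U(z)=o(|1-z|)$ as $z\to1$. So~\eqref{eqn-angle} and continuity show that $\arg\psi(s)$ converges to either $\theta/2$ or $-\theta/2$ as $s\downarrow0$. A finite nonzero mean would give the limit $\pm\pi/2$. Zero mean and finite variance would give the limit $0$. Since $0<\theta<\pi$, the last assertion follows.

We claim that $U(z)=O(|1-z|^\beta)$ for some $\beta>1$. This is clear if $\bar p=0$, so assume $\bar p\ne0$. Choose $\beta'\in(1,2)$ and $\varphi>\theta/2$ with $\beta'\varphi<\pi/2$. Choose $s_0>0$ such that $f(s)\neq0$ and $0<|\arg\psi(s)|<\varphi$ for $0<|s|\le s_0$. The curve $\Gamma:=\psi([-s_0,s_0])$ consists of two conjugate arcs starting from $0$.

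For small $a>0$, let $\Omega$ be the component of $\{0<|w|<a,\ |\arg w|<\varphi\}\setminus\Gamma$ which contains the real interval $(0,a)$. The two arcs separate this interval from the rays $\arg w=\pm\varphi$. Hence $\partial\Omega\subset\Gamma\cup\{|w|=a\}$. The function $\re U(1-w)$ is harmonic in $\Omega$, continuous on its closure, and zero on $\Gamma$. The function $\re w^{\beta'}$ is positive on $\overline\Omega\setminus\{0\}$. By the maximum principle, $|U(1-w)|\le Cw^{\beta'}$ for $w\in(0,a)$.

For real $w\in(0,a)$, the variable $(1-w)^K-1+Kw$ is nonnegative, and it is at least $Kw/2$ when $Kw\ge2$. So~\eqref{eqn-U} gives $\E[K;K\ge2/w]\le Cw^{\beta'-1}$. Thus $\E K^\beta<\infty$ for $\beta\in(1,\beta')$, and the claim follows from~\eqref{eqn-taylor}.

The claim and~\eqref{eqn-imag} give~\eqref{eqn-rel2}. The claim and~\eqref{eqn-angle} show that $\arg\psi$ is within $O(|\psi|^{\beta-1})$ of its limit. This gives~\eqref{eqn-rel1}, since $\re\psi=\E[1-\cos s\xi]$ and $\im\psi=-\ep(I_+-I_-)$.
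\end{proof}

\subsection{Mellin transforms}

We use two classical facts about the function $z\mapsto\E Z^z$, where $Z\ge0$ and $a:=\sup\{z>0:\E Z^z<\infty\}$ is positive and finite; see \cite[Chapters~II and~V]{Wid}. By Landau's theorem, this function is singular at $a$. If it extends meromorphically to a neighborhood of the line $\re z=a$, and its only pole on that line is a simple pole at $a$, then $\PP(Z>u)\sim cu^{-a}$, where $-ac$ is the residue. This second fact is the Wiener--Ikehara theorem, applied to $u\mapsto\E[Z^{a+1};1\le Z\le u]$ and followed by an integration by parts.

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm-stationary}]
Let $a:=\sup\{z>0:\E|\xi|^z<\infty\}$. Lemmas~\ref{lem-exist} and~\ref{lem-holder} show that $a\in[1/2,2]$. For each $a'<a$ we have $|\psi(s)|=O(s^{a'})$; if $a'>1$, this uses $\E\xi=0$. Hence the error terms in~\eqref{eqn-rel1} and~\eqref{eqn-rel2} are $O(s^{a+\delta})$ for some $\delta\in(0,1)$. Let
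\[
S:=\{0<\re z<a+\delta\},\qquad M_\pm(z):=\E\big[|\xi|^z;\ \pm\ep\xi>0\big].
\]
For $0<\re z<\min(1,a)$, Fubini's theorem gives
\begin{align*}
\int_0^\infty s^{-z-1}I_\pm(s)\,ds&=-\Gamma(-z)\sin\Big(\frac{\pi z}2\Big)M_\pm(z),\\
\int_0^\infty s^{-z-1}\E[1-\cos s\xi]\,ds&=-\Gamma(-z)\cos\Big(\frac{\pi z}2\Big)\big(M_+(z)+M_-(z)\big),
\end{align*}
where $\Gamma$ now denotes the Gamma function.

The function $I_--\tau I_+$ is bounded. By~\eqref{eqn-rel2}, its transform extends to $S$ with at most a simple pole at $z=1$ and no other singularity. The function $1/(\Gamma(-z)\sin(\pi z/2))$ is analytic on $S$ and vanishes at $1$. Therefore
\begin{equation}\label{eqn-ratio}
M_--\tau M_+\quad\text{extends analytically to }S .
\end{equation}
Similarly,~\eqref{eqn-rel1} shows that
\[
\sin\Big(\frac{\pi z}2\Big)(M_+-M_-)-\iota\tan\Big(\frac\theta2\Big)\cos\Big(\frac{\pi z}2\Big)(M_++M_-)
\]
extends analytically to $S$. By~\eqref{eqn-ratio}, so does $\Delta M_+$, where
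\[
\Delta(z):=(1-\tau)\sin\Big(\frac{\pi z}2\Big)-\iota(1+\tau)\tan\Big(\frac\theta2\Big)\cos\Big(\frac{\pi z}2\Big).
\]
The zeros of $\Delta$ are simple, and they are the points of $\iota\alpha_++2\Z$. So $M_+$ and $M_-$ are meromorphic on $S$, with at most simple poles at these points. By Landau's theorem, $a$ is a pole of $M_++M_-$, and hence of $M_+$. Since $a\le2$, we conclude that $a\in\{\alpha_+,\alpha_-\}$.

If $\ep=-$, then $\xi$ is integrable, so $a=\alpha_-$ and $\E\xi=0$. If $\ep=+$ and $\xi$ were integrable, then $\E\xi=0$, and taking expectations in~\eqref{eqn-rde} would give $0=1+\frac r2\E|\xi|$. So in this case $a=\alpha_+$.

We now apply the Wiener--Ikehara theorem to $M_+$ and to $M_++M_-$. By~\eqref{eqn-ratio}, their residues at $\alpha$ are in the ratio $1:1+\tau$. This gives the stated tail asymptotics.
\end{proof}

\section{From labels to distances}\label{sec-dist}

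The \emph{weight} of a path $v_0\to\dots\to v_m$ is $\omega_{v_1}+\dots+\omega_{v_m}$. Let $D^\omega(a,v)$ be the smallest (if $\ep=-$) or largest (if $\ep=+$) weight of an $a$-path to $v$, and set $D^\omega(a,a):=0$. By locality, $D^\omega(a,v)$ is determined by the symbols and weights in $(a,v]$. It can only increase when $a$ decreases. Indeed, for $a'<a$, every $a'$-path to $v$ ends with an $a$-path, and every $a$-path extends backward to an $a'$-path.

\subsection{Upper bound}

For a state $\sigma=(x,x^*)$ and $k\in\N$, let
\[
\osc_k(\sigma):=\max_{j\le k}\,\max\big(|x_1+\dots+x_j|,\ |x_1^*+\dots+x_j^*|\big).
\]
By Theorem~\ref{thm-stationary}, the variable $\xi\mathbf 1_{|\xi|\le u}$ has mean $O(u^{1-\alpha})$ and variance $O(u^{2-\alpha})$. Truncation at level $u$ and Kolmogorov's maximal inequality therefore give
\begin{equation}\label{eqn-osc}
\Pi(\osc_k>u)\le Cku^{-\alpha},\qquad k\in\N,\ u>0 .
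\end{equation}

Fix $n$ and take the labeling from Theorem~\ref{thm-stationary}.

\begin{lem}\label{lem-compare}
If $X(1,n)$ contains at most $k$ orders, then for every $v\in[0,n]$,
\[
\big|D^\omega(0,v)-(B(v)-B(0))\big|\le\osc_k(\sigma_0).
\]
\end{lem}

\begin{proof}
Iterating~\eqref{eqn-bellman} expresses $B(v)$, for $v\ge1$, as the optimum over $0$-paths to $v$ of the weight of the path plus an initial value. This initial value is either $B(0)$ or the label of a burger which is available at time $0$ and is consumed by time $n$. Such a burger is among the $k$ freshest of its type at time $0$, so its label is within $\osc_k(\sigma_0)$ of $B(0)$.
\end{proof}

\begin{prop}\label{prop-upper}
The variables $n^{-1/(2\alpha)}D^\omega(0,n)$ are tight.
\end{prop}

\begin{proof}
Suppose $|X(1,n)|<k$. The freshest hamburger which is available at both times $0$ and $n$ is among the $k$ freshest hamburgers at each of these times. So $|B(n)-B(0)|\le\osc_k(\sigma_0)+\osc_k(\sigma_n)$, and Lemma~\ref{lem-compare} gives
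\[
D^\omega(0,n)\le2\osc_k(\sigma_0)+\osc_k(\sigma_n).
\]
Take $k=\lceil A\sqrt n\rceil$ with $A$ large. The claim follows from~\eqref{eqn-osc} and the tightness of $n^{-1/2}|X(1,n)|$.
\end{proof}

\subsection{Lower bound}

For $a<b$, $k\in\N$, and $u>0$, let $G(a,b;k,u)$ be the event that the following two conditions hold.
\begin{itemize}
\item The word $X(a+1,b)$ contains at least $k$ burgers of each type.
\item We have $D^\omega(a,v)\ge u$ for $v=b$, and for $v=j-1$ whenever $X_j$ is one of the $k$ freshest burgers of its type at time $b$.
\end{itemize}
This event is determined by the symbols and weights in $(a,b]$. It increases when $a$, $k$, or $u$ decreases.

We first show that such an event has uniformly positive probability. The idea is that the word can avoid most of the initial labels at a polynomial cost, whereas keeping the final labels nearly constant has an exponential cost.

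\begin{lem}\label{lem-positive}
There are $c,\delta>0$ such that for all large $m$,
\[
\PP\big(G(0,m;\lceil\delta\sqrt m\rceil,\delta m^{1/(2\alpha)})\big)\ge c .
\]
\end{lem}

\begin{proof}
Let $N\ge2$ be an integer to be chosen, let $k$ be large, and set $n:=N^2k^2$. By~\eqref{eqn-osc}, we can fix a constant $A_0$ such that, with $L:=A_0k^{1/\alpha}$, the event
\[
E_1:=\{\osc_{2k}(\sigma_0)\le L\}
\]
has probability at least $1/2$.

Let $E_2$ be the event that $X(1,n)$ contains at most $k$ orders and more than $Nk$ hamburgers. Consider the event that both coordinates of the Brownian motion in~\eqref{eqn-bm} stay above $-1/(2N)$ until time $1$ and end above $1$. It has probability at least $2N^{-C_0}$, with $C_0$ independent of $N$. To see this, require on each of $O(\log N)$ dyadic time scales that both coordinates increase by a fixed multiple of the spatial scale, without first dropping by more than a small multiple of it. These events are independent, and Brownian scaling bounds their probabilities from below. So $\PP(E_2)\geq N^{-C_0}$ for large $k$. By locality and Theorem~\ref{thm-stationary}, $E_2$ is independent of $E_1$.

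For $l\in[0,N]$, let $\rho_l+1$ be the index of the $(lk+1)$th freshest hamburger at time $n$. Let $E_3$ be the event that the labels of two of these hamburgers differ by more than $8L$. The $N$ successive differences are independent copies of $\xi_1+\dots+\xi_k$. After division by $k^{1/\alpha}$, this sum converges in law to a stable variable with unbounded support. Hence $\PP(E_3^c)\le(1-c_1)^N$ for large $k$, where $c_1>0$ does not depend on $N$. We fix $N$ so that $(1-c_1)^N\le N^{-C_0}/8$.

Let $k':=\lfloor\delta'k\rfloor$ for some $\delta'\in(0,1)$. Let $E_4$ be the event that $\osc_{k'}(\sigma_{\rho_l})\le L$ for each $l$ with $\rho_l\ge0$. For $i\in[0,n)$, the event $\{\rho_l=i\}$ is determined by $X_{i+1}\cdots X_n$, so it is independent of $\sigma_i$. By~\eqref{eqn-osc}, $\PP(E_4^c)\le C(N+1)\delta'$. We fix $\delta'$ so that this is at most $N^{-C_0}/8$. Then
\[
\PP(E_1\cap E_2\cap E_3\cap E_4)\ge N^{-C_0}/4 .
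\]

Suppose that all four events occur. By $E_2$, each $\rho_l$ is nonnegative, so the corresponding hamburger has label $B(\rho_l)$. Lemma~\ref{lem-compare} gives $B(v)\ge B(0)-L$ for all $v\in[0,n]$. By $E_3$, there is therefore an $l$ with $B(\rho_l)>B(0)+4L$. By $E_4$, the $k'$ freshest burgers of each type at time $\rho_l$ have labels greater than $B(0)+3L$. None of them was produced by time $0$. Indeed, such a burger would have been among the $k+k'\le2k$ freshest of its type at time $0$, contrary to $E_1$. Lemma~\ref{lem-compare} now shows that $G(0,\rho_l;k',2L)$ occurs.

For $i\in[1,n)$, the event $G(0,i;k',2L)$ is independent of $\{\rho_l=i\}$. By translation invariance and monotonicity, its probability is at most that of $G(0,n;k',2L)$. Summing over $i$ and $l$ gives
\[
\PP\big(G(0,n;k',2L)\big)\ge\frac{N^{-C_0}}{4(N+1)} .
\]
For general large $m$, take $k=\lfloor\sqrt m/N\rfloor$ and use monotonicity again.
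\end{proof}

\begin{prop}\label{prop-lower}
The variables $n^{1/(2\alpha)}/D^\omega(0,n)$ are tight.
\end{prop}

\begin{proof}
Fix $\eta>0$. Let $c$ and $\delta$ be as in Lemma~\ref{lem-positive}, and choose $J\in\N$ with $(1-c)^J\le\eta$. For an integer $Q\geq2$ and $j\in[0,J]$, set $t_j:=n-\lfloor nQ^{-j}\rfloor$. For $j\in[1,J]$, set $m_j:=t_j-t_{j-1}$ and
\[
G_j:=G\big(t_{j-1},t_j;\lceil\delta\sqrt{m_j}\rceil,\delta m_j^{1/(2\alpha)}\big),\qquad H_j:=\big\{|X(t_j+1,n)|\le\delta\sqrt{m_j}\big\}.
\]
The events $G_j$ are independent. So for large $n$, at least one of them occurs with probability at least $1-\eta$. Since $(n-t_j)/m_j\to1/(Q-1)$, we can fix $Q$ so that for large $n$, all of the $H_j$ occur with probability at least $1-\eta$.

Suppose that $G_j\cap H_j$ occurs. By $H_j$, every $t_j$-path to $n$ starts at one of the vertices $v$ in the definition of $G_j$. Each of these satisfies $D^\omega(t_{j-1},v)\geq\delta m_j^{1/(2\alpha)}$. If $\ep=-$, we split an optimal $t_{j-1}$-path to $n$ at this vertex. If $\ep=+$, we concatenate an optimal path to such a vertex with a $t_j$-path from it to $n$. In both cases, for large $n$,
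\[
D^\omega(0,n)\ge D^\omega(t_{j-1},n)\ge\delta m_j^{1/(2\alpha)}\geq\delta\Big(\frac{n}{2Q^J}\Big)^{1/(2\alpha)} .
\]
This holds with probability at least $1-2\eta$, and $J$ and $Q$ do not depend on $n$.
\end{proof}

\subsection{Removing the weights}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Condition on $X$. At most $2^m$ directed paths of length $m$ end at $n$, and the weight of each is a sum of $m$ independent exponential variables. By Chernoff's bound, there is an absolute constant $a\in(0,1)$ such that this sum lies in $[am,m/a]$ except with probability $4^{-m}$.

Fix $m_0\in\N$. With probability at least $1-2^{1-m_0}$, these bounds hold for all paths of length $m\ge m_0$ which end at $n$. A shorter path can be extended backward to length $m_0$. So on this event, every path which ends at $n$ has weight between $a(m-m_0)$ and $(m+m_0)/a$, where $m$ is its length. Optimizing over $0$-paths gives
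\[
a\big(D_\ep(0,n)-m_0\big)\le D^\omega(0,n)\le a^{-1}\big(D_\ep(0,n)+m_0\big).
\]
Since $m_0$ is arbitrary, the theorem follows from Propositions~\ref{prop-upper} and~\ref{prop-lower}.
\end{proof}

\section{Open problems}\label{sec-open}

\begin{enumerate}
\item Theorem~\ref{thm-main} gives tightness only. Show that $n^{-1/(2\alpha_\pm)}D_\pm(0,n)$ converges in law, jointly with the walk in~\eqref{eqn-bm}, and relate the limit to the directed LQG metrics conjectured in \cite{BG}.
\item Both FK exponents in Corollary~\ref{cor-fk} tend to $1/2$ as $q\to4$. Determine the order of $D_\pm(0,n)$ when $q=4$.
\item Prove the analogue of Theorem~\ref{thm-main} for maps with a fixed finite number of edges.
\item Find the exponent for shortest paths when $y\ne1$ and all of the edges $i-1\to i$ are allowed. Our proof of Proposition~\ref{prop-invariant} does not apply to this graph, since a special order no longer discards the labels computed inside a block.
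\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BCS} M.~Bal\'azs, E.~Cator, and T.~Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11, 2006.

\bibitem{BLR} N.~Berestycki, B.~Laslier, and G.~Ray. Critical exponents on Fortuin--Kasteleyn weighted planar maps. \emph{Comm. Math. Phys.} 355, 2017.

\bibitem{BG} J.~Borga and E.~Gwynne. Directed distances in bipolar-oriented triangulations: exact exponents and scaling limits. arXiv:2510.26123.

\bibitem{BGS} J.~Borga, E.~Gwynne, and O.~Sol\'e-Pi. Tightness of longest directed path distances in bipolar-oriented planar maps. arXiv:2612.18917.

\bibitem{BGW} J.~Borga, E.~Gwynne, and Y.~Wang. Directed distances in spanning-tree-decorated planar maps: exact exponent, scaling limit and universality. arXiv:2609.22514.

\bibitem{Bus} Busemann functions for directed distances in bipolar-oriented planar maps. Preprint, arXiv:2612.18914.

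\bibitem{Uni} Universality of directed distances in bipolar-oriented planar maps. Preprint, arXiv:2612.18916.

\bibitem{Chen} L.~Chen. Basic properties of the infinite critical-FK random map. \emph{Ann. Inst. Henri Poincar\'e D} 4, 2017.

\bibitem{DMS} B.~Duplantier, J.~Miller, and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.

\bibitem{GKMW} E.~Gwynne, A.~Kassel, J.~Miller, and D.~B. Wilson. Active spanning trees with bending energy on planar maps and SLE-decorated Liouville quantum gravity for $\kappa>8$. \emph{Comm. Math. Phys.} 358, 2018. arXiv:1603.09722.

\bibitem{GMS} E.~Gwynne, C.~Mao, and X.~Sun. Scaling limits for the critical Fortuin--Kasteleyn model on a random planar map I: cone times. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.

\bibitem{KW} A.~Kassel and D.~B. Wilson. Active spanning trees and Schramm--Loewner evolution. \emph{Phys. Rev. E} 93, 2016.

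\bibitem{She} S.~Sheffield. Quantum gravity and inventory accumulation. \emph{Ann. Probab.} 44, 2016.

\bibitem{Wid} D.~V. Widder. \emph{The Laplace Transform}. Princeton University Press, 1941.

\end{thebibliography}

\end{document}
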